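\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}

\title[Selflessness, buildings and CAT(0) spaces]{Selflessness for groups acting on affine buildings and CAT(0) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A non-trivial group acting properly on a uniformly locally finite affine building is shown to have a selfless reduced $C^*$-algebra if and only if its amenable radical is trivial. The building may be exotic and of any type, and nothing further is assumed about the action. The same equivalence holds for all CAT(0) groups and their subgroups. For arbitrary discrete isometry groups of proper cocompact CAT(0) spaces, $C^*$-simplicity implies selflessness. The proofs rest on a dynamical criterion: a group with a topologically free boundary of finite entropy is selfless.
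\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the reduced $C^*$-algebras of countable discrete groups acting on spaces of non-positive curvature. A group $G$ is \emph{$C^*$-simple} if $C^*_r(G)$ is simple. A non-trivial group is \emph{selfless} if $C^*_r(G)$ is selfless in the sense of Robert \cite{Rob}, that is, if $C^*_r(G*\Z)$ has a trace-preserving embedding into an ultrapower of $C^*_r(G)$ extending the diagonal embedding. In that case $C^*_r(G)$ is simple, and has stable rank one, strict comparison and a unique quasitrace \cite[Theorem~3.1]{Rob}.

It is open whether every non-trivial $C^*$-simple group is selfless \cite[Problem~XCI]{STW}. This is known for acylindrically hyperbolic groups \cite{AGKP,Oza}, linear groups \cite{Vig} and groups with a faithful extreme boundary \cite{Ari}, among others. We prove it for the groups of the title.

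\subsection{Groups acting on buildings}
Our affine buildings are polysimplicial complexes with their CAT(0) metric and complete apartment system. They are \emph{uniformly locally finite}: the number of alcoves at a vertex is bounded. For a thick locally finite building this is automatic, unless some factor is a tree.

\begin{thm}\label{thm:building}
Let $G$ be a non-trivial group acting properly by automorphisms on a uniformly locally finite affine building. The following are equivalent:
\begin{enumerate}
\item the amenable radical of $G$ is trivial;
\item $G$ is $C^*$-simple;
\item $G$ is selfless.
\end{enumerate}
\end{thm}

Ciobotaru and Le Bars \cite[Theorem~1.2]{CLB} obtained $C^*$-simplicity for groups \emph{of general type}, a geometric form of Zariski density that requires strongly regular hyperbolic elements (see also Remark~\ref{rem:finite}). Le Bars, Leibtag and Vigdorovich \cite{LLV} then proved selflessness for type-preserving cocompact lattices in type $\tilde A_2$, and for those acting freely in type $\tilde C_2$. Their method extends to groups of general type that satisfy a non-domesticity condition, and it also excludes mixed identities, which we do not consider. Bell \cite{Bel} showed that selflessness passes to ICC overgroups of finite index.

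In Theorem~\ref{thm:building} the building may be reducible or of type $\tilde G_2$. The group may have torsion, be infinitely generated, contain no regular element, or fix points at infinity. In the setting of \cite{CLB} the theorem reads as follows.

\begin{cor}\label{cor:general}
Let $X$ be a thick, uniformly locally finite affine building and let $G<\operatorname{Aut}(X)$ act properly. If $G$ is of general type, then $G$ is selfless if and only if it has no non-trivial finite normal subgroup. If $X$ is irreducible and $G$ is cocompact, then $G$ is selfless.
\end{cor}

\begin{rem}\label{rem:finite}
The condition on finite normal subgroups is needed, and should be added to Theorem~1.2 in the first version of \cite{CLB}. To each vertex of the Cayley tree of $F_2$, attach two isomorphic branches so as to obtain a $6$-regular tree. Let $\Z/2\Z$ exchange the two branches at every vertex. Then $F_2\times\Z/2\Z$ acts faithfully and properly. It is of general type, since every non-empty closed invariant set of ends is infinite, but it is not $C^*$-simple.
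\end{rem}

\subsection{Groups acting on CAT(0) spaces}
A \emph{CAT(0) group} is a group acting properly and cocompactly on a proper CAT(0) space.

\begin{thm}\label{thm:cat0}
Let $X$ be a proper CAT(0) space whose isometry group is cocompact. A non-trivial group acting properly on $X$ by isometries is selfless if and only if it is $C^*$-simple. In particular, a non-trivial subgroup of a CAT(0) group is selfless if and only if its amenable radical is trivial.
\end{thm}

\subsection{Boundaries of finite entropy}
Let $|\cdot|:G\to[0,\infty)$ be symmetric and subadditive, but not necessarily proper. For an action of $G$ on a compact metric space $(Y,d)$, put
\[d_R(y,y')=\sup\{d(gy,gy') : |g|\le R\},\]
where we assume $|e|=0$. The action has \emph{finite entropy} if for each $\delta>0$ there is $h$ such that, for all $R\ge1$, some set of at most $e^{hR}$ points is $\delta$-dense for $d_R$. This is a variant of the entropy of Ghys, Langevin and Walczak \cite{GLW}. It passes to closed invariant subsets and to finite products.

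\begin{thm}\label{thm:entropy}
Let $Y$ be a compact metric $G$-space of finite entropy with no invariant probability measure. If $\Prob(Y)$ contains a topologically free $G$-boundary, then $G$ is selfless.
\end{thm}

In particular, the boundary may be $Y$ itself. The operator-algebraic part of the proof is Ozawa's Toeplitz argument \cite[\S5]{Oza}, which builds on \cite{HP}. The combinatorial input, Proposition~\ref{prop:operator}, is modelled on his property $\mathrm P_{\mathrm{PHP}}$, but allows a small proportion of errors. We obtain this input by choosing group elements at random. An entropy count replaces the algebraic geometry of \cite{Vig} and the opposition geometry of \cite{LLV}.

The implication $(1)\Rightarrow(2)$ of Theorem~\ref{thm:building} has a separate proof. If it failed, $2^k$ elements of length $O(k)$ would generate a finite group of order at least $2^{2^k}$, which is too large for the building. A different growth argument for $C^*$-simplicity, under rapid decay, appears in \cite{BGK}.

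\subsection{Further developments}
The problem for arbitrary $C^*$-simple groups remains open. We also do not know whether a trivial amenable radical suffices for all the groups in the first sentence of Theorem~\ref{thm:cat0}. Our proof for buildings uses that only finitely many angles occur between directions of given types.

\section{CAT(0) spaces and affine buildings}

\subsection{The visual boundary}
Our general reference is \cite{BH}. Let $X$ be a proper CAT(0) space with base point $o$, and let $\overline X=X\cup\partial X$ carry the cone topology. We write $\gamma_{x,\xi}$ for the ray from $x$ to $\xi$, and $b_\xi$ for the Busemann function vanishing at $o$. The angular metric $\angle$ on $\partial X$ is lower semicontinuous, and
\begin{equation}\label{eq:slope}
\lim_{t\to\infty}b_\eta(\gamma_{x,\zeta}(t))/t=-\cos\angle(\eta,\zeta).
\end{equation}
Two points are \emph{opposite} if their angle is $\pi$. For an isometry $g$, set $|g|=d(o,go)$ and $\beta(g,\eta)=b_\eta(g^{-1}o)$. Then
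\begin{equation}\label{eq:cocycle}
\beta(gh,\eta)=\beta(g,h\eta)+\beta(h,\eta),\qquad b_{g\eta}(go)=-\beta(g,\eta).
\end{equation}
For $m\in\Prob(\partial X)$, the function $f_m=\int b_\eta\,dm(\eta)$ is convex and $1$-Lipschitz, and $f_{gm}\circ g-f_m$ is constant.

Call $X$ \emph{tame} if its Tits boundary is finite-dimensional and, for some $h$ and all $R\ge1$, the ball $B(o,R)$ is covered by $e^{hR}$ sets of diameter at most $1$. Uniformly locally finite affine buildings are tame, and so are proper spaces with cocompact isometry group (see \cite{Kle} for the dimension). Closed convex subsets of tame spaces are tame.

\begin{lem}\label{lem:entropy}
If $X$ is tame, every isometric action on $X$ induces an action of finite entropy on $\partial X$.
\end{lem}

\begin{proof}
The sets $V_r=\{(\eta,\eta') : d(\gamma_{o,\eta}(r),\gamma_{o,\eta'}(r))\le1\}$, $r\ge1$, form a basis of the uniformity of $\partial X$. Let $(\eta,\eta')\in V_{3rR}$ with $R\ge1$, and let $|g|\le R$. At time $3rR$, the rays from $g^{-1}o$ to $\eta$ and $\eta'$ are at distance at most $2R+1\le3R$. By convexity, $(g\eta,g\eta')\in V_r$. It remains to cover $B(o,3rR)$ by $e^{3hrR}$ sets of diameter at most $1$.
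\end{proof}

An action on $X$ is \emph{minimal} if it preserves no non-empty proper closed convex subset.

\begin{prop}[{\cite[Propositions~3.2 and 1.5]{CM09}}]\label{prop:CM}
Let $X$ be a proper CAT(0) space with finite-dimensional Tits boundary.
\begin{enumerate}
\item If a chain of non-empty closed convex subsets has empty intersection, then the intersection of their boundaries has a canonical circumcenter. This point is fixed by every isometry preserving that intersection.
\item If some group acts minimally on $X$, then no non-empty proper closed convex subset has boundary $\partial X$.
\end{enumerate}
\end{prop}

\subsection{Types and angles}
Let $X$ now be an affine building, with spherical building at infinity $X^\infty$. Oriented segments and points of $\partial X$ have a \emph{type} in the model spherical chamber, and the type is continuous on $\partial X$. Two segments that leave a point at angle $0$ share an initial piece. Only finitely many angles occur between segments, or between boundary points, of two given types \cite[\S4]{KL}.

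Consequently, among boundary points of one type, opposition is an open relation, and every set that is relatively compact for $\angle$ is finite.

\subsection{Transverse buildings}
We recall a standard construction, see \cite[\S4.8]{KL} and \cite{Lee}. Let $\sigma$ be a simplex of $X^\infty$ and let $\xi$ be an interior point of $\sigma$. Choose a point opposite $\xi$, and let $P$ be the union of the lines joining it to $\xi$. Then $P=\R^s\times X_\sigma$, where $s=\dim\sigma+1$. The factor $X_\sigma$ is a point or a uniformly locally finite affine building, and its building at infinity is the link of $\sigma$.

Each ray to $\xi$ eventually lies in $P$. Hence for $x\in X$ there is a unique $\pi(x)\in P$ with $\gamma_{x,\xi}(t)=\gamma_{\pi(x),\xi}(t)$ for large $t$. Suppose that $G$ acts on $X$, preserves types at infinity and fixes $\sigma$. Then $g*x=\pi(gx)$ defines an action on $P$, by translations on $\R^s$ and by automorphisms on $X_\sigma$. It induces the natural action on the link. For $\sigma=\emptyset$ we take $P=X_\sigma=X$, with the original action.

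\begin{lem}\label{lem:small}
Assume moreover that $G$ acts properly on $X$, and let $x\in P$. There is $C$ such that, for all $R\ge1$, the elements $g$ with $g*x=x$ and $d(x,gx)\le R$ generate a group of order at most $e^{CR}$. In particular, stabilizers of points of $P$ are locally finite, and stabilizers of points of $X_\sigma$ are amenable.
\end{lem}

\begin{proof}
We may assume $\sigma\ne\emptyset$. For such an element $g$, the rays $\gamma_{x,\xi}$ and $g\gamma_{x,\xi}$ coincide from some first time $t_0$ on. If $t_0>0$, the segments from $\gamma_{x,\xi}(t_0)$ to $x$ and to $gx$ make a non-zero angle. This angle is at least a constant $\alpha>0$ depending only on the type of $\xi$. Comparison gives $d(x,gx)\ge2t_0\sin(\alpha/2)$.

Thus all these elements fix $\gamma_{x,\xi}(\kappa R)$, where $\kappa^{-1}=2\sin(\alpha/2)$. The group they generate moves $x$ by at most $2\kappa R$. By properness and uniform local finiteness, only $e^{O(R)}$ elements of $G$ do so. Finally, the stabilizer of a point of $X_\sigma$ is an extension of a locally finite group by a group of translations.
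\end{proof}

\section{Topological boundaries}

A \emph{$G$-boundary} is a minimal, strongly proximal compact $G$-space. It is \emph{topologically free} if no element $a\ne e$ fixes a non-empty open set pointwise. In a boundary, every finite set can be moved into every non-empty open set.

We use the following facts about the Furstenberg boundary $\partial_FG$, see \cite{KK,BKKO}. For each non-empty compact $G$-space $Y$ there is a continuous equivariant map $\partial_FG\to\Prob(Y)$, and its image is a boundary. The kernel of the action on $\partial_FG$ is the amenable radical, point stabilizers are amenable, and the fixed set of each element is open. The action is free if and only if $G$ is $C^*$-simple.

A subgroup is \emph{confined} if some finite subset of $G\setminus\{e\}$ meets all its conjugates. By Kennedy's theorem \cite{Ken}, $G$ is $C^*$-simple if and only if it has no amenable confined subgroup. We write $G_z^0$ for the group of elements fixing a neighborhood of a point $z$ pointwise.

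\begin{lem}\label{lem:topfree}
Let $G$ be $C^*$-simple and let $Z$ be a $G$-boundary. If $G_z^0$ is amenable for some $z\in Z$, then $Z$ is topologically free.
\end{lem}

\begin{proof}
Suppose that $a\neq e$ fixes a non-empty open set. Finitely many translates of this set cover $Z$. The corresponding finite set of conjugates of $a$ meets every $G^0_{gz}=gG_z^0g^{-1}$, so $G_z^0$ is confined.
\end{proof}

\section{Boundaries of finite entropy}

In this section, we prove Theorem~\ref{thm:entropy}.

\subsection{A combinatorial criterion}

\begin{prop}\label{prop:operator}
Suppose that for every $\eps>0$ and every finite $F\subseteq G$ containing $e$, the following exist: a finite set $I$ with $|I|\ge1/\eps$ and an involution $i\mapsto\bar i$; elements $t_i\in G$ with $t_{\bar i}=t_i^{-1}$; sets $C_i\subseteq B_i\subseteq G$; and a number $M\ge1$, such that for all $x\in G$,
\begin{enumerate}
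\item[(a)] $t_ix\in B_i$ if and only if $x\notin B_{\bar i}$;
\item[(b)] $x$ belongs to at most $M$ of the sets $B_i$;
\item[(c)] for $a\in F$, we have $aC_i\cap C_j=\emptyset$ unless $a=e$ and $i=j$;
\item[(d)] $t_ix\in C_i$ for all but at most $\eps|I|/M$ indices $i$.
\end{enumerate}
Then $G$ is selfless.
\end{prop}

\begin{proof}
Let $A=C^*_r(G)$, with trace $\tau$, and consider on $\ell^2(G)$ the operators
\[T=|I|^{-1/2}\sum_i1_{C_i}\lambda(t_i),\qquad T'=|I|^{-1/2}\sum_i1_{B_i}\lambda(t_i).\]
By (a), $T'+T'^*=|I|^{-1/2}\sum_i\lambda(t_i)\in A$. The matrix $|I|^{1/2}(T'-T)$ has non-negative entries. Its row sums are at most $M$ by (b), and its column sums are at most $\eps|I|/M$ by (d). The Schur test gives $\|T'-T\|\le\sqrt\eps$. By (c) and (d),
\[T^*\lambda(a)T=0\ \ (a\in F\setminus\{e\}),\qquad \|T^*T-1\|\le\eps,\qquad \|T^*\delta_x\|^2\le\eps\ \ (x\in G).\]
Let $F$ increase to $G$ and let $\eps\to0$. We obtain an element $T$ of an ultrapower $B(\ell^2G)^{\mathcal U}$ such that, for all $a\in A$,
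\[T^*aT=\tau(a)1,\qquad T+T^*\in A^{\mathcal U},\qquad \psi(aTT^*a^*)=0,\]
where $\psi$ is the limit of the vector states at $\delta_e$.

We conclude as in \cite[\S5]{Oza}. Let $\mathcal T$ be the Toeplitz algebra, with shift $v$ and vacuum state. The reduced free product $A*\mathcal T$ is universal for the relations $v^*av=\tau(a)1$, see \cite[\S4.6]{BO}. So there is a homomorphism $\Theta:A*\mathcal T\to B(\ell^2G)^{\mathcal U}$ which is the identity on $A$ and sends $v$ to $T$.

The algebra $A*\mathcal T$ is densely spanned by $A$ and by words that begin with $av$ or end with $v^*a$. Both $\psi\circ\Theta$ and the free product state vanish on these words, so the two states agree. This state is a faithful trace on $A*C^*(1,v+v^*)$. Hence $\Theta$ embeds that algebra in $A^{\mathcal U}$ and preserves the trace. By \cite[Theorem~2.6]{Rob}, one such embedding, with any non-trivial free factor, implies selflessness.
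\end{proof}

\subsection{Scores of random words}
Let $Y$ be as in Theorem~\ref{thm:entropy}. There is no invariant measure, so by Hahn--Banach the span of the functions $f\circ g-f$ contains a strictly positive function. Choose $g_1,\dots,g_r\in G$ and real $f_1,\dots,f_r\in C(Y)$ with
\[\frac1r\sum_uf_u(g_uy)-\bar f(y)\ge1\quad(y\in Y),\qquad\text{where }\bar f=\frac1r\sum_uf_u.\]
For a word $w=(u_1,\dots,u_k)$ and $y\in Y$, put $y_0=y$, $y_j=g_{u_j}y_{j-1}$, $g_w=g_{u_k}\cdots g_{u_1}$, and
\[S_w(y)=\frac1k\sum_{j=1}^k(f_{u_j}-\bar f)(y_j).\]

\begin{lem}\label{lem:azuma}
There is $c>0$ such that, for all large $k$, all $y\in Y$ and $w$ uniformly distributed,
\[\PP\big(S_w(y)\le\tfrac23\big)\le e^{-ck},\qquad \PP\big(S_w(g_w^{-1}y)\ge\tfrac13\big)\le e^{-ck}.\]
\end{lem}

\begin{proof}
Up to a bounded error, $kS_w(y)=\sum_j(f_{u_j}(y_j)-\bar f(y_{j-1}))$. Given $u_1,\dots,u_{j-1}$, the $j$-th term has mean at least $1$. If instead the endpoint $y_k$ is prescribed, then $y_j$ depends only on $u_{j+1},\dots,u_k$. Given these letters, $(f_{u_j}-\bar f)(y_j)$ has mean $0$. Both estimates follow from Azuma's inequality.
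\end{proof}

Choose $\delta>0$ such that each $f_u-\bar f$ varies by at most $1/6$ between $\delta$-close points. Let $h$ be the entropy constant for $\delta$, and let $L=1+\max_u|g_u|$. Fix an integer $K\geq 1$ with
\begin{equation}\label{eq:K}
cK>3hL.
\end{equation}
The argument depends on $K$ being chosen before $F$ and $\eps$.

\subsection{The random construction}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
Let $Z\subseteq\Prob(Y)$ be a topologically free boundary. Given $F$ and $\eps$, put $\eta=\eps/(10K)$ and fix an integer $N\ge\max(2,8K/\eta)$.

The group $G$ is infinite, and by Baire's theorem it has a free orbit in $Z$. So there are non-empty open sets $U_1,\dots,U_N\subseteq Z$ such that, for $a\in F$,
\begin{equation}\label{eq:U}
aU_q\cap U_{q'}=\emptyset\quad\text{unless }a=e\text{ and }q=q'.
\end{equation}
Choose continuous functions $\chi_q:Z\to[0,1]$ that vanish outside $U_q$ and take the value $1$. Since $Z$ is a boundary, $\sup_{s\in G}\int\chi_q(sz)\,d\theta(z)=1$ for every $\theta\in\Prob(Z)$. The minimax theorem gives finitely supported $m_q\in\Prob(G)$ with
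\begin{equation}\label{eq:m}
\int\chi_q(sz)\,dm_q(s)\ge1-\eta\qquad(z\in Z).
\end{equation}

Let $k$ be large, $n=k^3$ and $R=3Lk$. Let $I=\{1,\dots,2n\}$, with the involution exchanging $2j-1$ and $2j$; we call its orbits \emph{edges}. Give $i$ the color $q(i)\in\{1,\dots,N\}$ congruent to $i$ modulo $N$. Thus $q(i)\ne q(\bar i)$, and each color occurs at most $2|I|/N$ times.

Choose independently $s_i\in G$ with law $m_{q(i)}$ for all $i$, and uniform words $w_i$ of length $k$ for odd $i$. For odd $i$, set
\begin{gather*}
t_i=s_ig_{w_i}s_{\bar i}^{-1},\qquad t_{\bar i}=t_i^{-1},\\
\Phi_i(y)=S_{w_i}(g_{w_i}^{-1}s_i^{-1}y),\qquad \Phi_{\bar i}(y)=1-S_{w_i}(s_{\bar i}^{-1}y),\\
A_i=\{\Phi_i\ge\tfrac12\},\qquad A_{\bar i}=\{\Phi_{\bar i}>\tfrac12\}.
\end{gather*}
Since $\Phi_i(t_iy)+\Phi_{\bar i}(y)=1$, for every $i\in I$ we have
\begin{equation}\label{eq:orient}
t_iy\in A_i\iff y\notin A_{\bar i}.
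\end{equation}
We claim that the following hold with probability tending to $1$ as $k\to\infty$.
\begin{enumerate}
\item[(E1)] No $y\in Y$ lies in $A_j$ for $K$ indices $j$ from distinct edges.
\item[(E2)] For no $y\in Y$ are there $K$ pairs $(i,j)$, involving $2K$ distinct edges, with $t_iy\in A_j$ for each pair.
\item[(E3)] For each $z\in Z$, we have $t_iz\in U_{q(i)}$ for all but $3\eta|I|$ indices $i$.
\end{enumerate}

\emph{Proof of (E1) and (E2).} Fix a set $Y'$ of at most $e^{3hLk}$ points that is $\delta$-dense for $d_R$. Let $t$ be $e$ or some $t_i$. The value $\Phi_j(ty)$ involves only points $gy$ with $|g|\le2Lk+O(1)$, and this is at most $R$ for large $k$. So if $ty\in A_j$ and $d_R(y,y')\le\delta$, then $\Phi_j(ty')\ge1/3$.

By Lemma~\ref{lem:azuma}, $\PP(\Phi_j(y')\ge1/3)\le e^{-ck}$ for each fixed point $y'$. Distinct edges carry independent data. Conditioning on the elements $t_i$ in the case of (E2), we see that each of the two statements fails with probability at most
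\[e^{3hLk}(2n)^{2K}e^{-cKk}.\]
This tends to $0$ by \eqref{eq:K}.

\emph{Proof of (E3).} Fix $z\in Z$. Condition on the words and on the $s_j$ with $j$ even. The variables $\chi_{q(i)}(t_iz)$ with $i$ odd are then independent, with means at least $1-\eta$ by \eqref{eq:m}. The same holds with the parities exchanged. By Hoeffding's inequality,
\begin{equation}\label{eq:hoeff}
\PP\Big(\sum_{i\in I}\big(1-\chi_{q(i)}(t_iz)\big)>2\eta|I|\Big)\le2e^{-2\eta^2n}.
\end{equation}
Let $E$ be the set of all possible values of the $t_i$. It consists of $e^{O(k)}$ elements of length at most $R$. Choose a finite set $\Psi\subseteq C(Y)$ and $\rho>0$, both independent of $k$, such that for $z,z'\in Z$,
\[\max_{\psi\in\Psi}|z(\psi)-z'(\psi)|\le4\rho\implies\max_q|\chi_q(z)-\chi_q(z')|\le\eta.\]
Sample $O(k)$ independent points from a given $z\in Z$. By Hoeffding's inequality and a union bound, with positive probability their empirical measure $z^*$ satisfies $|tz(\psi)-tz^*(\psi)|\le\rho$ for all $t\in E$ and $\psi\in\Psi$. By finite entropy, we can move the sample points into a fixed set of $e^{O(k)}$ points, at the cost of replacing $\rho$ by $2\rho$. Only $e^{O(k^2)}$ measures $z^*$ then occur.

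Pick one $z'\in Z$ for each of them. For every $z\in Z$, one of these points satisfies $|\chi_q(tz)-\chi_q(tz')|\le\eta$ for all $q$ and all $t\in E$. Since $n=k^3$, a union bound in \eqref{eq:hoeff} over the points $z'$ proves (E3).

\emph{Conclusion.} Fix a realization satisfying (E1)--(E3), and points $y_*\in Y$ and $z_*\in Z$. Put $B_i=\{x\in G : xy_*\in A_i\}$ and
\[C_i=\{x\in B_i : xz_*\in U_{q(i)},\ \text{and } x\notin B_j\text{ for all }j\ne i\text{ with }q(j)=q(i)\}.\]
We check Proposition~\ref{prop:operator} with $M=2K$. Conditions (a), (b) and (c) follow from \eqref{eq:orient}, (E1) and \eqref{eq:U} respectively.

For (d), fix $x\in G$. By (a) and (b), at most $2K$ indices satisfy $t_ix\notin B_i$. By (E3), at most $3\eta|I|$ indices satisfy $t_ixz_*\notin U_{q(i)}$. Next take a maximal family of pairs $(i,j)$ with $t_ix\in B_j$, in which all the edges involved are distinct. By (E2), these edges make up a set $J$ of at most $4K$ indices.

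Suppose that $t_ix\in B_j$ with $j\ne i$ and $q(j)=q(i)$. Then $j\ne\bar i$, so by maximality $i$ or $j$ lies in $J$. In both cases $q(i)\in q(J)$, which happens for at most $8K|I|/N\le\eta|I|$ indices $i$. For large $k$, the total number of exceptions is at most $2K+4\eta|I|\le5\eta|I|=\eps|I|/M$.
\end{proof}

\section{Barycenters}

In \cite{CLB}, stabilizers are controlled by the barycenter of a generic triple of chambers. Such triples need not exist in our limit sets, and we use finitely many measures instead. The proof uses the convexity methods of \cite{AB,CM09}.

\begin{prop}\label{prop:bary}
Let $G$ act on an unbounded tame CAT(0) space $X$. Assume that no orbit in $\partial X$ is relatively compact for $\angle$. Then there are continuous equivariant maps $\varphi_1,\dots,\varphi_r:\partial_FG\to\Prob(\partial X)$ and points $p_1,\dots,p_r\in\partial_FG$, with $r\geq1$, such that the group $H$ fixing all the measures $\varphi_j(p_j)$ has the following properties.
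\begin{enumerate}
\item The kernel $H_0$ of some homomorphism $H\to\R^r$ fixes a point of $X$.
\item For each $a\in G$, the points $bo$, where $b\in H$ is conjugate in $G$ to $a$, form a bounded set.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal M$ be the union of the images of all continuous equivariant maps $\partial_FG\to\Prob(\partial X)$. Put
\[D=\{x\in X : f_m(x)\le0\text{ for all }m\in\mathcal M\},\qquad\Sigma=\partial D.\]
The set $D$ is closed and convex, and contains $o$. A point $\zeta$ lies in $\Sigma$ if and only if every $f_m$, $m\in\mathcal M$, is non-increasing along every ray to $\zeta$. Hence $\Sigma$ is closed and $G$-invariant. We claim that it is empty.

Suppose not. Since $G$ fixes no point of $\partial X$, Zorn's lemma and Proposition~\ref{prop:CM}(1) give a closed convex set $D_0\subseteq D$ which is minimal subject to $\partial D_0=\Sigma$. For $m\in\mathcal M$, each non-empty sublevel set of $f_m|_{D_0}$ has boundary $\Sigma$. So $f_m$ is constant on $D_0$. Busemann functions are convex, so $b_\eta$ is affine on $D_0$ for all $\eta$ in the support of $m$.

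Take an equivariant map $\partial_FG\to\Prob(\Sigma)$, and let $\Lambda\subseteq\Sigma$ be the closure of the union of the supports of its values. It is compact and invariant, and $b_\eta$ is affine on $D_0$ for all $\eta\in\Lambda$. For $x\in D_0$ and $\eta,\zeta\in\Lambda$, formula \eqref{eq:slope} gives
\[\cos\angle(\eta,\zeta)=b_\eta(x)-b_\eta(\gamma_{x,\zeta}(1)).\]
Thus $\angle$ is continuous on $\Lambda\times\Lambda$, and $\Lambda$ is compact for $\angle$. This contradicts the hypothesis and proves the claim.

It follows that $D$ is bounded. By compactness of a large sphere about $o$, there are finitely many $m_j=\varphi_j(p_j)\in\mathcal M$ such that $f=\max_jf_{m_j}$ is positive on that sphere. As $f$ is convex and $f(o)=0$, all its sublevel sets are bounded.

For $b\in H$ we have $f_{m_j}(bx)=f_{m_j}(x)+\chi_j(b)$, where $\chi_j:H\to\R$ is a homomorphism and $|\chi_j(b)|\le\inf_xd(x,bx)$. The common kernel of the $\chi_j$ fixes the circumcenter of $\{f\le0\}$, which gives (1). If $b$ is conjugate to $a$, then $f(bo)=\max_j\chi_j(b)\le|a|$, which gives (2).
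\end{proof}

\begin{cor}\label{cor:tame}
Let $G$ be a non-trivial $C^*$-simple group acting on a tame CAT(0) space $X$ with amenable point stabilizers. If $G$ preserves no probability measure on $\partial X$, then $G$ is selfless.
\end{cor}

\begin{proof}
Since $G$ is not amenable, $X$ is unbounded. An isometric action on a compact metric space has an invariant measure, so Proposition~\ref{prop:bary} applies. The resulting group $H$ is amenable by (1).

The space $Y=(\partial X)^r$ has no invariant measure, and has finite entropy by Lemma~\ref{lem:entropy}. Let $Z\subseteq\Prob(Y)$ be the image of $\partial_FG$ under $\varphi=\varphi_1\otimes\dots\otimes\varphi_r$, and let $z\in Z$. A finitely generated subgroup of $G_z^0$ fixes a non-empty open subset of $Z$. Hence some conjugate of it fixes all the points $\varphi(p_j)$, and therefore lies in $H$. So $G_z^0$ is amenable. Now apply Lemma~\ref{lem:topfree} and Theorem~\ref{thm:entropy}.
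\end{proof}

\section{$C^*$-simplicity}

This section proves the following part of Theorem~\ref{thm:building}.

\begin{thm}\label{thm:simple}
A group with trivial amenable radical that acts properly on a uniformly locally finite affine building $X$ is $C^*$-simple.
\end{thm}

Suppose that there is a counterexample acting on $X$. Its subgroups of finite index are counterexamples too. Indeed, they have trivial amenable radical, and an ICC group with a $C^*$-simple subgroup of finite index is $C^*$-simple \cite[Proposition~19]{dlH}. Choose a counterexample $G$ that preserves types at infinity and fixes a simplex $\sigma$ of $X^\infty$, possibly empty, with $\dim\sigma$ as large as possible.

We let $G$ act on $X_\sigma$, and $|g|$ now refers to this action. By Lemma~\ref{lem:small}, point stabilizers are amenable, so $X_\sigma$ is not a point. By maximality of $\sigma$, there is no finite orbit in $\partial X_\sigma$. Hence no orbit is relatively compact for $\angle$. Let $p_1,\dots,p_r$, $H$ and $H_0$ be given by Proposition~\ref{prop:bary} for $X_\sigma$. From now on, the base point $o\in X_\sigma$ is a fixed point of $H_0$.

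\subsection{Covering an orbit by fixed sets}

\begin{lem}\label{lem:cover}
There are an element $a\ne e$ of finite order and a finite set $Q$ of conjugates of $a$ such that each point of $Go$, and each point of $\partial_FG$, is fixed by some element of $Q$.
\end{lem}

\begin{proof}
Since $G$ is not $C^*$-simple, some $a_0\ne e$ has a non-empty open fixed set in $\partial_FG$. Every finite subset of $\partial_FG$ is therefore fixed by a conjugate of $a_0$. No conjugate acts trivially, because the amenable radical is trivial. So infinitely many conjugates fix $p_1,\dots,p_r$, and these lie in $H$.

By Proposition~\ref{prop:bary}(2), two distinct ones, $b$ and $b'$, agree on a vertex of $X_\sigma$. Being conjugate, they induce the same translation of $\R^s$. Thus $a=b^{-1}b'$ fixes a point of $P$, and has finite order by Lemma~\ref{lem:small}. It fixes $p_1$, so its fixed set in $\partial_FG$ is non-empty and open.

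By compactness, there is a finite set $Q$ of conjugates of $a$ such that each $r$-tuple in $\partial_FG$ is fixed by an element of $Q$. Given $g\in G$, choose $b\in Q$ fixing $gp_1,\dots,gp_r$. Then $g^{-1}bg$ is a torsion element of $H$, so it lies in $H_0$. Hence $b$ fixes $go$.
\end{proof}

\subsection{A limit set}

\begin{lem}\label{lem:walk}
There is a probability measure $\nu$ on $\partial X_\sigma$, with support $\Lambda$, such that:
\begin{enumerate}
\item $\Lambda$ is invariant, lies in the closure of $Go$, and consists of points of one type;
\item for $\nu\otimes\nu$-almost every $(\xi^+,\xi^-)$, the two points are opposite and there are $h_k\in G$ with $h_k^{\pm1}o\to\xi^\pm$;
\item $a$ acts non-trivially on $\Lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mu\in\Prob(G)$ be symmetric and fully supported, with $\sum_g\mu(g)|g|<\infty$. Let $(Z_k)$ be the associated random walk. As $G_o$ is amenable and $G$ is not, $\PP(Z_ko=x)\le\|\lambda(\mu)\|^k$ for all $x$, and $\|\lambda(\mu)\|<1$. The orbit $Go$ grows at most exponentially, so the drift $\ell=\lim|Z_k|/k$ is positive.

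By the theorem of Karlsson and Margulis \cite{KM}, there is almost surely a point $\xi$ with $d(Z_ko,\gamma_{o,\xi}(\ell k))=o(k)$. Its law $\nu$ is $\mu$-stationary, so $\Lambda$ is invariant. The type of $\xi$ is invariant under the shift of the increments, hence almost surely constant. This gives (1).

Let $(Z'_k)$ be an independent copy of the walk, with limit $\xi'$. Both $Z_k^{-1}Z'_k$ and $h_k=Z_kZ_k'^{-1}$ have law $\mu^{*2k}$. So, almost surely along a fixed subsequence, their lengths are $2\ell k+o(k)$. The estimate for $Z_k^{-1}Z_k'$ gives $\angle(\xi,\xi')=\pi$. The triangle with vertices $o$, $Z_ko$, $h_ko$ has sides $\ell k$, $\ell k$, $2\ell k$ up to $o(k)$, so its comparison angle at $o$ tends to $0$. Hence $h_ko\to\xi$, and likewise $h_k^{-1}o\to\xi'$. This gives (2).

The kernel $G_1$ of the action on $\Lambda$ is normal in $G$, so its amenable radical is trivial. It fixes a point of $\partial X_\sigma$, hence a simplex of $X^\infty$ strictly containing $\sigma$. By maximality of $\sigma$, it is $C^*$-simple. If $a\in G_1$, then $Q\subseteq G_1$. By Lemma~\ref{lem:cover}, the stabilizer in $G_1$ of a point of $\partial_FG$ is then an amenable confined subgroup of $G_1$. This is impossible, which proves (3).
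\end{proof}

\subsection{Ping-pong}

\begin{lem}\label{lem:pingpong}
Let $W,W_1,\dots,W_m$ be non-empty open subsets of $\Lambda$, with $m\ge1$. Let $O\supseteq W$ be open in $\overline{X_\sigma}$. There are $v_j\in W_j$ and $g_1,g_2\in G$ such that every non-empty reduced word $w$ in $g_1,g_2$ satisfies $wo\in O$ and $wv_j\in W$ for all $j$.
\end{lem}

\begin{proof}
We begin with two consequences of the convexity of Busemann functions.

(i) Suppose that $x_k\to\xi\in\partial X_\sigma$, that $\zeta_k\to\zeta$, and that $b_{\zeta_k}(x_k)/d(o,x_k)\to-1$. Then $b_\zeta(\gamma_{o,\xi}(t))\le-t$ for all $t$, so $\xi=\zeta$.

(ii) Suppose that $h_k^{\pm1}o\to\xi^\pm$, and let $D$ be a compact set of points opposite $\xi^-$. If $\eta_k\to\eta$ in $D$, then for all $t>0$,
\[\liminf_k\beta(h_k,\eta_k)/|h_k|\ge b_\eta(\gamma_{o,\xi^-}(t))/t.\]
By \eqref{eq:slope}, $\beta(h_k,\cdot)/|h_k|\to1$ uniformly on $D$. By \eqref{eq:cocycle} and (i), $h_k\to\xi^+$ uniformly on $D$.

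Choose $\xi_1^\pm,\xi_2^\pm\in W$ and $v_j\in W_j$ independently, according to the normalized restrictions of $\nu$. Almost surely these points are pairwise opposite, and both pairs $(\xi_i^+,\xi_i^-)$ are as in Lemma~\ref{lem:walk}(2). Opposition is open on $\Lambda$. So each $\xi_i^\pm$ has a compact neighborhood $V_i^\pm\subseteq W$ in $\Lambda$ whose points are opposite the other three points $\xi^\pm_{i'}$. Let $V$ be the union of these four neighborhoods. Let $D_i^\pm$ consist of the $v_j$ and the three neighborhoods other than $V_i^\pm$.

By (i) and compactness, there are $\eps\in(0,1)$ and $R>0$ such that
\begin{equation}\label{eq:O}
\zeta\in V,\quad d(o,x)\ge R,\quad b_\zeta(x)\le-(1-\eps)d(o,x)\quad\implies\quad x\in O.
\end{equation}
By (ii), there are $g_1,g_2\in G$ such that
\[g_i^{\pm1}D_i^\mp\subseteq V_i^\pm,\qquad\beta(g_i^{\pm1},\cdot)\ge(1-\eps)|g_i|\ge R\ \text{ on }D_i^\mp.\]
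Let $w$ be a non-empty reduced word. Induction on its length gives $wv_j\in V$, and \eqref{eq:cocycle} gives $\beta(w,v_j)\ge\max\{(1-\eps)|w|,R\}$. In particular $|w|\ge R$. Since $b_{wv_j}(wo)=-\beta(w,v_j)$, we get $wo\in O$ from \eqref{eq:O}.
\end{proof}

\subsection{Large finite subgroups}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
Shrinking $\Lambda$ at most once for each element of $Q$, we find a non-empty open set $W\subseteq\Lambda$ such that each $b\in Q$ fixes either all points of $W$ or none. Let $Q'$ be the set of elements of the first kind. Let $O\supseteq W$ be the open set of points of $\overline{X_\sigma}$ fixed by no element of $Q\setminus Q'$. By Lemma~\ref{lem:cover}, each point of $Go\cap O$ is fixed by an element of $Q'$. In particular $Q'\ne\emptyset$.

For $b\in Q'$, the set $W_b$ of points of $\Lambda$ moved by $b$ is open, and is non-empty by Lemma~\ref{lem:walk}(3). Lemma~\ref{lem:pingpong} gives points $v_b\in W_b$ and elements $g_1,g_2$. For each of the $2^k$ positive words $w$ of length $k$, choose $b(w)\in Q'$ fixing $wo$, and put
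\[c_w=w^{-1}b(w)w,\qquad u_w=w^{-1}v_{b(w)}.\]
Then $c_w$ moves $u_w$. For $w'\ne w$ it fixes $u_{w'}$, because $ww'^{-1}v_{b(w')}\in W$. So no $c_w$ lies in the group generated by the others. Adding these generators one at a time at least doubles the order at each step. Hence the group $\Gamma_k$ that they generate has order at least $2^{2^k}$.

On the other hand, $c_w$ fixes $o$, and it acts trivially on $\R^s$ because it has finite order. So $c_w*x=x$ for $x=(0,o)\in P$. In the metric of $X$ we have $d(x,c_wx)=O(k)$. Lemma~\ref{lem:small} gives $|\Gamma_k|\le e^{O(k)}$, a contradiction for large $k$.
\end{proof}

\section{Selflessness}

\subsection{Affine buildings}

\begin{proof}[Proof of Theorem~\ref{thm:building}]
The implications $(3)\Rightarrow(2)\Rightarrow(1)$ hold for all groups, and $(1)\Rightarrow(2)$ is Theorem~\ref{thm:simple}. Assume (2). Let $Y\subseteq\partial X$ be the compact set of barycenters of chambers at infinity. It has finite entropy by Lemma~\ref{lem:entropy}.

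The stabilizer of any $m\in\Prob(Y)$ is amenable, see \cite{Lec}. We recall the reason. Fix a special vertex $x$. For a chamber $C$ at infinity, let $\theta_n(C)$ be the uniform measure on the alcoves that lie in $B(x,n)$ and in the sector from $x$ to $C$. Two sectors with the same chamber at infinity share a subsector, so $\|g\theta_n(C)-\theta_n(gC)\|_1\to0$ for all $g$ and $C$. The measures $\int\theta_n\,dm$ are thus asymptotically invariant under the stabilizer of $m$. Since alcove stabilizers are finite, that group is amenable.

As $G$ is not amenable, $Y$ has no invariant measure. By Lemma~\ref{lem:topfree}, every boundary in $\Prob(Y)$ is topologically free. Theorem~\ref{thm:entropy} gives (3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:general}]
The flag limit set of a group of general type is a boundary and contains a generic triple \cite[Theorem~4.4, Corollaries~6.5 and 6.6]{CLB}. The amenable radical acts trivially on this boundary, so it fixes the barycenter of the triple \cite[Proposition~5.3]{CLB} and is finite. In the cocompact case, the flag limit set is the set of all chambers at infinity, on which $G$ acts faithfully \cite[Proposition~6.1 and Lemma~2.3]{CLB}. The radical is then trivial. Now apply Theorem~\ref{thm:building}.
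\end{proof}

\subsection{CAT(0) spaces}
To apply Corollary~\ref{cor:tame}, we must remove Euclidean factors and fixed points at infinity. We do so by taking limits of conjugate actions, in the spirit of \cite{CM13}.

\begin{proof}[Proof of Theorem~\ref{thm:cat0}]
Let $G$ be non-trivial and $C^*$-simple, acting properly on $X$. The kernel of the action is finite, hence trivial. So $G$ is a discrete subgroup of the locally compact group $\mathbf G=\Isom(X)$. Let $\mathcal R\subseteq\operatorname{Hom}(G,\mathbf G)$ be the closure, for pointwise convergence, of the set of conjugates of the inclusion.

Consider all $\rho\in\mathcal R$ and all non-empty closed convex subsets $E\times X'\subseteq X$, with $E$ Euclidean, such that $\rho(G)$ preserves the subset and its splitting. Choose one with $\dim E$ maximal. We show that the induced action on $X'$, after shrinking $X'$, satisfies the hypotheses of Corollary~\ref{cor:tame}.

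\emph{There is no fixed point in $\partial X'$.} Otherwise, let $\gamma$ be a ray in $\{0\}\times X'$ to a fixed point. Each $\rho(g)$ has bounded displacement along $\gamma$. Choose $h_n\in\mathbf G$ such that the points $h_n\gamma(n)$ stay bounded. Along a subsequence:
\begin{itemize}
\item $h_n\rho(\cdot)h_n^{-1}$ converges to some $\rho'\in\mathcal R$;
\item $h_n(E\times X')$ converges to a closed convex set $E\times X''$, which $\rho'(G)$ preserves together with its splitting;
\item $h_n\gamma(n+\cdot)$ converges to a line in $\{0\}\times X''$, along which each $\rho'(g)$ has bounded displacement.
\end{itemize}
The union of the lines of $X''$ parallel to this line is invariant, and splits off a factor $\R$ invariantly. This contradicts the maximality of $\dim E$.

By Zorn's lemma and Proposition~\ref{prop:CM}(1), we may now shrink $X'$ so that the action on it is minimal.

\emph{There is no invariant $m\in\Prob(\partial X')$.} Otherwise, $G$ permutes the non-empty sublevel sets of $f_m$, which all have the same boundary. By Proposition~\ref{prop:CM}(1) and the previous step, $f_m$ attains its minimum. By minimality of the action it is constant. So $b_\eta$ is affine on $X'$ for each $\eta$ in the support of $m$.

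Fix such an $\eta$. For distinct $x,y\in X'$, the first variation formula gives $\angle_x(y,\eta)+\angle_y(x,\eta)=\pi$. Hence $\gamma_{x,\eta}$ and $\gamma_{y,\eta}$ stay at constant distance \cite[II.9.3]{BH}. Thus $x\mapsto\gamma_{x,\eta}(1)$ is an isometric embedding with constant displacement $1$. Its image is closed and convex with full boundary, so it is onto by Proposition~\ref{prop:CM}(2). It is therefore a non-trivial Clifford translation, and $X'$ has a non-trivial canonical Euclidean factor \cite[II.6.15]{BH}. This again contradicts maximality.

\emph{Point stabilizers are amenable.} Let $\Gamma\le G$ fix $x\in X'$. Then $\rho(\Gamma)$ lies in the stabilizer of the flat $E\times\{x\}$, which is a closed amenable subgroup of $\mathbf G$. So for every finitely supported symmetric $\mu\in\Prob(\Gamma)$, the operator $\sum_g\mu(g)\lambda_{\mathbf G}(\rho(g))$ on $L^2(\mathbf G)$ has norm $1$. It is a strong limit of the corresponding operators for conjugates of the inclusion. Since $\Gamma$ is discrete in $\mathbf G$, those all have norm $\|\lambda_\Gamma(\mu)\|$. Hence $\|\lambda_\Gamma(\mu)\|=1$, and $\Gamma$ is amenable by Kesten's criterion.

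The space $X'$ is tame, so Corollary~\ref{cor:tame} shows that $G$ is selfless. The converse holds for all groups.

Finally, amenable subgroups of a CAT(0) group are finitely generated and virtually abelian \cite[Corollary~B]{AB}, so there are only countably many. A group with countably many amenable subgroups and trivial amenable radical is $C^*$-simple \cite[Theorem~1.7]{BKKO}. This proves the last assertion.
\end{proof}

\end{document}
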